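\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ent{\operatorname{Ent}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\mh{\mathcal{H}}
\newcommand\mg{\mathcal{G}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[A quantitative Fulton conjecture]{A Quantitative Form of a Conjecture of Fulton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Littlewood-Richardson coefficients of $\GL(r)$ satisfy
$c^{N\lambda}_{N\mu,N\nu}\leq (c^{\lambda}_{\mu,\nu})^{N^2}$ for all $r$ and all
$N\geq 10^7$, and that the exponent $N^2$ is best possible. For smaller $N$ we
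obtain a larger exponent, which also depends only on $N$. The saturation theorem
and Fulton's conjecture are the cases $c^{\lambda}_{\mu,\nu}=0$ and
$c^{\lambda}_{\mu,\nu}=1$.
\end{abstract}
\maketitle

\section{Introduction}
Let $V_\lambda$ be the irreducible representation of $\GL(r)$ with highest weight
$\lambda$, and let $c^{\lambda}_{\mu,\nu}$ be its multiplicity in
$V_\mu\otimes V_\nu$. For partitions $\lambda,\mu,\nu$ put
$$c(N)=c^{N\lambda}_{N\mu,N\nu}.$$
The saturation theorem of Knutson and Tao \cite{KT} says that $c(1)=0$ forces
$c(N)=0$. Fulton's conjecture says that $c(1)=1$ forces $c(N)=1$. It was
established by Knutson, Tao and Woodward \cite{KTW}, and geometrically by Belkale
\cite{Bel}; see also \cite{DW,Res}. Ikenmeyer \cite{Ike} and Sherman \cite{She}
showed that $c(1)=2$ forces $c(N)=N+1$, as predicted in \cite{KTT}. For Kostka
numbers, Garber, Pak and Slonim \cite{GPS} showed that each value of $c(1)$ allows
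only finitely many functions $c(N)$.

One would like a single inequality covering all values of $c(1)$. Okounkov's
log-concavity conjecture \cite{Ok} would give $c(N)\leq c(1)^N$, but Chindris,
Derksen and Weyman \cite{CDW} found triples with $c(1)=\binom{k+2}{2}$ and
$c(2)=\binom{k+5}{5}$ for every $k$. We determine the correct exponent for all but
finitely many $N$.

\begin{theorem}\label{main}
Let $N\geq 2$. Put $H=\sum_{i=1}^{N-1}1/i$ and $\theta=1870\,NH(H+240)$.
\begin{enumerate}
\item[(a)] If $N\geq 10^7$, then for all partitions $\lambda,\mu,\nu$,
$$c^{N\lambda}_{N\mu,N\nu}\ \leq\ \bigl(c^{\lambda}_{\mu,\nu}\bigr)^{N^2}.$$
\item[(b)] For every $N\geq2$ and all partitions,
$c(N)\leq c(1)^{\max(N^2,\,N+\theta)}$.
\item[(c)] For every $N\geq 2$ and every $\gamma<N^2$, there are partitions with
$c(1)\geq 2$ and $c(N)>c(1)^{\gamma}$.
\end{enumerate}
\end{theorem}

We expect (a) to hold for all $N$, but have not been able to prove it for
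$2\leq N<10^7$. The constants have not been optimized. Our argument uses neither
saturation nor Fulton's conjecture, so (b) contains a proof of both.

The theorem also applies to the $s$-fold tensor products of \cite{Bel}. Suppose
$|\lambda_1|+\dots+|\lambda_s|=rk$, and let $\sigma/\tau$ be a skew diagram whose
components are the partitions $\lambda_1,\dots,\lambda_s$. Then
$$\dim\,[V_{N\lambda_1}\otimes\dots\otimes V_{N\lambda_s}]^{\SL(r)}
=c^{N\sigma}_{N\tau,N(k^r)}.$$
For the polarized moduli space $(\mathcal M,\mathcal L)$ of parabolic vector spaces
studied there, (a) therefore reads
$h^0(\mathcal M,\mathcal L^N)\leq h^0(\mathcal M,\mathcal L)^{N^2}$.

The proof uses hives for the \emph{conjugate} partitions, so that stretching refines
the grid. We restrict each fine hive to the coarse grid. A fiber of this restriction
is bounded by a count of $\GL(N)$-invariants on a trivalent graph, and each
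independent cycle of the graph contributes one factor with exponent
$\dim\SL(N)=N^2-1$. The same cycles are then used to construct many coarse hives.

Several ideas come from earlier work. Deforming a hive along a cycle goes back to
\cite{KT} (see \cite{Buch}). Hives are treated as flows in \cite{BI}, and a
different rounding procedure for hives is given in \cite{Kar}. Contracting a
spanning forest is a standard device for spin networks, for which see \cite{Baez}.
Part (c) is a hive version of the dimension count in \cite{CDW}.

\subsection{Conventions}
\begin{itemize}
\item The integer $N\geq 2$ is fixed, and $H,\theta$ are as in Theorem \ref{main}.
\item A dominant weight is a weakly decreasing sequence of integers, possibly
negative. The conjugate of a partition $\lambda$ is $\lambda'$.
\item Triangulations have \emph{vertices} and \emph{edges}. Graphs have
\emph{nodes}, \emph{arcs} and \emph{legs}, a leg being attached to one node only.
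\end{itemize}

\section{Some results and notation on hives}
\subsection{Hives}\label{hives}
Let $v_1,v_2,v_3$ be unit vectors in the plane with sum zero. Let $\Lambda$ be the
lattice they generate, and $\Lambda^*$ the set of linear forms with integer values
on $\Lambda$. The \emph{lattice lines}, that is, the lines through points of
$\Lambda$ parallel to some $v_k$, cut the plane into unit triangles. Let $\Delta$ be
the triangle with corners $0$, $nv_1$, $nv_1+nv_2$, with the induced triangulation.
A unit triangle is \emph{up} if it is a translate of $\frac1n\Delta$, and
\emph{down} otherwise.

A function on $\Delta$ will mean a real function on its vertices, extended linearly
over each unit triangle. Orient every edge along one of the $v_k$. The \emph{slope}
$\partial_eF$ is the value of $F$ at the head of $e$ minus its value at the tail.
The three slopes around a unit triangle add up to zero. An interior edge $e$ is the
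short diagonal of a unit rhombus $R_e$. The \emph{slack} $m_e(F)$ is the sum of $F$
over the two ends of $e$ minus its sum over the other two corners of $R_e$. Up to
sign, it is the difference of the slopes on either pair of opposite sides of $R_e$.

We call $F$ a \emph{hive} if all slacks are nonnegative, or equivalently if $F$ is
concave. The same definitions apply to any convex union of unit triangles. By
concavity, a hive attains its maximum at any vertex where it is at least as large as
at all neighboring vertices.

A form $z\in\Lambda^*$ \emph{supports} $F$ at the vertex $y$ if $F-z$ attains its
maximum at $y$. In this situation we use the following \emph{local notation}. The
neighbors of $y$ are $y_i$ ($i\in\ZZ/6$), in clockwise or counterclockwise order,
and $e_i$ is the edge $yy_i$. For $y_i\in\Delta$ put
$$s_i=s_i(F)=F(y)+z(y_i-y)-F(y_i)\geq 0.$$
If $e_i$ is interior, then
\begin{equation}\label{local}
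m_{e_i}(F)=s_{i-1}+s_{i+1}-s_i.
\end{equation}

\subsection{Counting hives}\label{counting}
Let $\alpha,\beta,\gamma$ be dominant weights of $\GL(n)$. The hive rule
\cite{KT,Buch} states that the number of integer hives on $\Delta$, up to an
additive constant, with these lists of slopes along the three sides is
\begin{equation}\label{hiverule}
\dim\,[V_\alpha\otimes V_\beta\otimes V_\gamma]^{\GL(n)}.
\end{equation}
The reflection exchanging $v_1$ and $v_2$ gives the same rule for a triangle
pointing down. We also need the rule for a rhombus, which is a form of Zelevinsky's
theorem \cite{Zel}.

\begin{lemma}\label{rhombus}
Consider integer hives on $\{iv_1+jv_2: 0\leq i,j\leq N\}$ whose slopes along the
sides $j=0$, $j=N$, $i=0$, $i=N$ are given dominant weights
$\alpha^-,\alpha^+,\beta^-,\beta^+$ of $\GL(N)$. If one exists, then
$\alpha^-\leq\alpha^+$ and $\beta^-\leq\beta^+$ entry by entry. Their number, up to
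an additive constant, is
$$\sum_\kappa c^{\alpha^+}_{\alpha^-,\kappa}\,c^{\beta^+}_{\beta^-,\kappa},$$
where $\kappa$ runs over partitions with at most $N$ rows.
\end{lemma}
\begin{proof}
After adding a linear form, the four weights are partitions. A hive is determined by
the matrix $(w_{ij})$ of its slacks on the edges parallel to $v_3$. This matrix is
nonnegative, with row sums $\alpha^+-\alpha^-$ and column sums $\beta^+-\beta^-$.
The remaining hive inequalities are
$$\alpha^-_i+\sum_{l<j}w_{il}\geq\alpha^-_{i+1}+\sum_{l\leq j}w_{i+1,l},\qquad
\beta^-_j+\sum_{l<i}w_{lj}\geq\beta^-_{j+1}+\sum_{l\leq i}w_{l,j+1}.$$
Write $w_{ij}$ letters $j$ in row $i$ of $\alpha^+/\alpha^-$. Place the diagram
$\beta^-$, with row $j$ filled by the letter $j$, above and to the right of it. The
inequalities say exactly that the result is a Littlewood-Richardson tableau. Its
content is $\beta^+$. In terms of Schur functions, the number of such tableaux is
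$\langle s_{\beta^-}s_{\alpha^+/\alpha^-},s_{\beta^+}\rangle
=\langle s_{\alpha^+/\alpha^-},s_{\beta^+/\beta^-}\rangle$, which is the stated sum.
\end{proof}

\subsection{Flows}\label{flows}
Call a set $X$ of interior edges of $\Delta$ \emph{sparse} if no unit triangle has
two sides in $X$. Such a set cuts $\Delta$ into \emph{pieces}: the rhombi $R_e$ with
$e\in X$, and the remaining unit triangles. We define a directed trivalent graph
$G_X$ as follows.
\begin{itemize}
\item A triangular piece has one node, which owns its three sides. A rhombic piece
has two nodes, each owning one pair of opposite sides.
\item An interior edge $e\notin X$ gives an arc between its two owners, directed
from the up triangle on $e$ to the down triangle. A boundary edge gives a leg
leaving its owner.
\item An edge $e\in X$ gives an arc between the two nodes of $R_e$. If $e$ is
parallel to $v_3$, this arc leaves the owner of the sides parallel to $v_1$. The
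other two directions are treated by permuting the indices cyclically.
\end{itemize}
For a function $\psi$ on $\Delta$, put $u_e(\psi)=\partial_e\psi$ if $e\notin X$ and
$u_e(\psi)=m_e(\psi)$ if $e\in X$. Then $u(\psi)$ is a \emph{flow}: inflow equals
outflow at each node. Conversely, a flow prescribes slopes which add up to zero
around each piece. So $u$ identifies functions modulo constants with flows, over
$\mathbb R$, $\ZZ$ or $\ZZ/2$. Functions vanishing on the boundary correspond to
\emph{circulations}, the flows which vanish on the legs.

A side in $X$ of a unit triangle is accompanied by two sides not in $X$. Also, any
unit rhombus has a pair of opposite sides of which at most one is in $X$. Hence
\begin{equation}\label{norms}
|\partial_e\psi|\leq 2\|u(\psi)\|_\infty,\qquad |m_e(\psi)|\leq 3\|u(\psi)\|_\infty .
\end{equation}

\section{The setting for the proof of Theorem \ref{main}}\label{setting}
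We may assume $|\lambda|=|\mu|+|\nu|$. Choose a positive integer
$n\geq\lambda_1,\mu_1,\nu_1$. Let $\mh_1$ be the set of integer hives on $\Delta$
which vanish at $0$ and have boundary slopes $\mu'$, $\nu'$ and
$(-\lambda'_n,\dots,-\lambda'_1)$. Define $\mh_N$ in the same way on $N\Delta$,
repeating each boundary slope $N$ times. Littlewood-Richardson coefficients are
unchanged when all three partitions are conjugated, so \eqref{hiverule} gives
$$|\mh_1|=c(1),\qquad |\mh_N|=c(N).$$
For $h\in\mh_N$ define a function $\pi(h)$ on the vertices of $\Delta$ by
$\pi(h)(y)=h(Ny)/N$. Its values lie in $\frac1N\ZZ$, and its boundary values are
those prescribed for $\mh_1$. It is a hive, because $Nm_e(\pi(h))$ is a sum of $N^2$
slacks of $h$.

\subsection{Supported hives}
\begin{definition}
A hive is \emph{supported} if at each vertex it is supported by some
$z\in\Lambda^*$.
\end{definition}
The linear part of $h$ on any unit triangle containing $Ny$ lies in $\Lambda^*$. It
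supports $h$ at $Ny$, and therefore supports $\pi(h)$ at $y$. Thus $\pi(h)$ is
supported.

\begin{proposition}\label{decomp}
Let $F$ be a supported hive on $\Delta$ with values in $\frac1M\ZZ$ and integer
boundary values. Then $MF=g_1+\dots+g_M$, where each $g=g_j$ is an integer hive with
the boundary values of $F$, and
$$|\partial_eg-\partial_eF|<2,\qquad |m_e(g)-m_e(F)|<3.$$
Every $z\in\Lambda^*$ which supports $F$ at a vertex also supports $g$ there.
\end{proposition}
\begin{proof}
Call an interior edge $e$ \emph{critical} if, for both pairs of opposite sides of
$R_e$, the closed interval between the two slopes of $F$ contains no integer. Take a
vertex $y$ and a form $z$ supporting $F$ there. We claim that
\begin{equation}\label{crit}
e_i\text{ critical}\ \Longrightarrow\ s_i>s_{i+1}\text{ and }s_i>s_{i-1}.
\end{equation}
Indeed, put $w=y_{i-1}-y=y_i-y_{i+1}$. The increments of $F$ along the two sides of
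$R_{e_i}$ in the direction $w$ are $z(w)-s_{i-1}$ and $z(w)+s_{i+1}-s_i$. If
$s_i\leq s_{i+1}$, the integer $z(w)$ lies between them. The other inequality is
symmetric.

By \eqref{crit}, $e_i$ and $e_{i+1}$ are never both critical. So the critical edges
form a sparse set $X$. Consider the polytope of flows $u$ on $G_X$ with
$\lfloor u_e(F)\rfloor\leq u_e\leq\lceil u_e(F)\rceil$ for all $e$. It is defined by
a totally unimodular system. By the theorem of Baum and Trotter \cite{BT}, every
integer point of its $M$-th dilate is a sum of $M$ of its integer points. Applying
this to $u(MF)$, we obtain $MF=g_1+\dots+g_M$ with integer functions $g_j$ having
the boundary values of $F$. The two estimates follow from \eqref{norms}.

Let $g=g_j$. Any weak inequality between an integer and the slope of $F$ on a
noncritical edge also holds for $g$. Form the numbers $s_i(g)$ using the same $z$.
If $e_i$ is not critical, we get $s_i(g)\geq 0$. If $e_i$ is critical, then
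$e_{i+1}$ and $y_iy_{i+1}$ are not, and \eqref{crit} gives
\begin{equation}\label{crit2}
s_i(g)\geq s_{i+1}(g)\geq 0.
\end{equation}
So all $s_i(g)$ are nonnegative. This proves the last assertion, once we know that
$g$ is a hive.

Let $e$ be an interior edge. If $e$ is critical, then
$m_e(g)\geq\lfloor m_e(F)\rfloor\geq0$. If neither $e$ nor any side of $R_e$ is
critical, then an integer separates the slopes of $F$ weakly on some pair of
opposite sides. It separates those of $g$ in the same order, so $m_e(g)\geq 0$.
Finally, suppose a side of $R_e$ is critical. Choose the local notation so that this
side is $e_1$ and $e=e_2$. Then $m_e(g)=(s_1(g)-s_2(g))+s_3(g)\geq0$ by
\eqref{crit2}.
\end{proof}

Any hive can be replaced by a supported one. For a hive $E$ on $\Delta$ with values
in $\frac1M\ZZ$, define
$$E^*(z)=\max_{x}\,(E(x)-z(x)),\qquad
\overline E(y)=\min_{z\in\Lambda^*}\,(E^*(z)+z(y)),$$
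where $x,y$ are vertices of $\Delta$ and $z\in\Lambda^*$. The minimum exists, since
its terms lie in $\frac1M\ZZ$ and are at least $E(y)$. The next lemma is essentially
a planar case of the conjugacy theorem of discrete convex analysis \cite{Mur}.

\begin{lemma}\label{closure}
Suppose $E$ has integer boundary values. Then $\overline E$ is a supported hive with
values in $\frac1M\ZZ$ and the same boundary values. Moreover $\overline E\geq E$
and $(\overline E)^*=E^*$.
\end{lemma}
\begin{proof}
We have $E\leq\overline E\leq E^*(z)+z$ for all $z$. This gives
$(\overline E)^*=E^*$, and shows that a form attaining the minimum at $y$ supports
$\overline E$ at $y$.

Let $y$ lie on the side of $\Delta$ parallel to $v_k$. Choose $z\in\Lambda^*$ with
$z(v_k)$ equal to the slope of $E$ on an edge of this side containing $y$. Add to
$z$ a large multiple of an integral form which vanishes on $v_k$ and increases into
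$\Delta$. The new form supports $E$ at $y$, so $\overline E(y)=E(y)$.

It remains to check the slacks, and by symmetry it suffices to treat edges parallel
to $v_3$. Write $x=x_1v_1+x_2v_2$ and $z_k=z(v_k)$. The triangle
$\Delta=\{0\leq x_2\leq x_1\leq n\}$ is closed under coordinatewise maximum and
minimum. Nonnegativity of these slacks says that $E$ is supermodular:
$$E(x\vee x')+E(x\wedge x')\geq E(x)+E(x').$$
Maximizing a supermodular function over some of its variables preserves
supermodularity, as one sees by applying the inequality to two maximizers
\cite{Top}. The same holds for minimizing a submodular function.

Now $E(x)-z(x)$ is supermodular in $(x_1,x_2,-z_1,-z_2)$. So $E^*$ is supermodular
in $(-z_1,-z_2)$, or equivalently submodular in $(-z_1,z_2)$. Hence $E^*(z)+z(y)$ is
submodular in $(-z_1,z_2,y_1,-y_2)$, where $y=y_1v_1+y_2v_2$. On each unit
coordinate square in $\Delta$, the function $\overline E$ is therefore submodular in
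$(y_1,-y_2)$. That is, it is supermodular in $(y_1,y_2)$.
\end{proof}

\subsection{The starting point}
For $F\in\pi(\mh_N)$, let $\rho(F)$ be the number of ordered $N$-tuples in $\mh_1$
with sum $NF$. Different $F$ use different tuples, so $\sum_F\rho(F)\leq c(1)^N$.
Theorem \ref{main}(b) thus follows from the inequality
\begin{equation}\label{goal}
|\pi^{-1}(F)|\ \leq\ \rho(F)\,c(1)^{\max(N^2-N,\,\theta)}.
\end{equation}
\textbf{From now on $F\in\pi(\mh_N)$ is fixed}, and we write $m_e=m_e(F)$.

\subsection{Construction of a graph with capacities}
List the interior edges of $\Delta$ in order of increasing $m_e$, breaking ties
arbitrarily. Let $X$ be the set of those $e$ which precede every side of $R_e$ that
is an interior edge. This set is sparse. From now on, flows are taken on $G=G_X$.

For $h\in\pi^{-1}(F)$ and an edge $e$ of $\Delta$, the slopes of $h$ along $Ne$ form
a dominant weight $\alpha_e(h)$ of $\GL(N)$, with sum $N\partial_eF$. Put
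$$\|\alpha\|=\frac1N\min_{k\in\ZZ}\sum_{i=1}^N|\alpha_i-k|,\qquad
p_e=\max_{h\in\pi^{-1}(F)}\|\alpha_e(h)\|.$$
The \emph{capacity} of the arc $e$ of $G$ is $q_e=p_e$ if $e\notin X$, and $q_e=m_e$
if $e\in X$. All capacities lie in $\frac1N\ZZ$.

Build a spanning forest $T$ of $G$ by running through the arcs in order of
decreasing capacity, and keeping each arc which does not close a cycle. Let $B$ be
the set of discarded arcs. For $t>0$, let $G(t)$ be the subgraph formed by the arcs
of capacity at least $t$. Since $T\cap G(t)$ is a spanning forest of $G(t)$, the
cycle space of $G(t)$ has dimension
$$d(t)=|\{e\in B: q_e\geq t\}|.$$

\begin{proposition}\label{upper}
With $\delta=3NH/(N^2-1)$, we have
$$|\pi^{-1}(F)|\leq\prod_{e\in B}(1+\delta q_e)^{N^2-1}.$$
\end{proposition}
\begin{proof}
Cut $N\Delta$ into the $N$-fold dilates of the pieces. A hive $h\in\pi^{-1}(F)$ is
determined by its restrictions to these, each taken up to a constant. Fix the
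weights $\alpha_e(h)$ for $e\notin X$, and count the restrictions by
\eqref{hiverule} and Lemma \ref{rhombus}. For $e\in X$, regard the partition
$\kappa$ in that lemma as a weight $\alpha_e$ on the arc $e$. It has size $Nm_e$, so
$\|\kappa\|\leq q_e$. We obtain
\begin{equation}\label{network}
|\pi^{-1}(F)|\leq\sum_{(\alpha_e)}\ \prod_{\text{nodes }x}\dim\Hom_{\GL(N)}
\Bigl(\bigotimes_{e\text{ into }x}V_{\alpha_e},\
\bigotimes_{e\text{ out of }x}V_{\alpha_e}\Bigr).
\end{equation}
Here the weight on an arc $e$ runs over the set $S_e$ of dominant weights with a
prescribed sum and with $\|\alpha\|\leq q_e$. The legs carry fixed weights with
equal entries, and hence one-dimensional representations.

Enlarge the sum by allowing all dominant weights on the arcs of $T$. These arcs can
then be contracted one at a time, by the identity
\begin{multline*}
\sum_\alpha\dim\Hom_{\GL(N)}(U_1,W_1\otimes V_\alpha)\,
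\dim\Hom_{\GL(N)}(V_\alpha\otimes U_2,W_2)\\
=\dim\Hom_{\GL(N)}(U_1\otimes U_2,W_1\otimes W_2).
\end{multline*}
Each component of $G$ becomes a single node. It contributes
$\dim\Hom_{\GL(N)}(U,U\otimes L)\leq(\dim U)^2$, where $L$ is one-dimensional and
$U$ is the tensor product of the $V_{\alpha_e}$ over its arcs in $B$. Thus
$$|\pi^{-1}(F)|\leq\prod_{e\in B}\ \sum_{\alpha\in S_e}(\dim V_\alpha)^2.$$

A weight in $S_e$ is determined by the differences $\alpha_i-\alpha_{i+1}$, whose
sum is at most $Nq_e$. So
$$|S_e|\leq\binom{Nq_e+N-1}{N-1}=\prod_{i=1}^{N-1}\Bigl(1+\frac{Nq_e}{i}\Bigr).$$
By Weyl's formula,
$\dim V_\alpha=\prod_{i<j}\bigl(1+\frac{\alpha_i-\alpha_j}{j-i}\bigr)$. If $k$
attains the minimum in $\|\alpha\|$, then
$$\sum_{i<j}\frac{\alpha_i-\alpha_j}{j-i}
=\sum_{i=1}^N(\alpha_i-k)\Bigl(\sum_{l=1}^{N-i}\frac1l-\sum_{l=1}^{i-1}\frac1l\Bigr)
\leq NHq_e.$$
Hence $\sum_{\alpha\in S_e}(\dim V_\alpha)^2$ is at most a product of
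$(N-1)+N(N-1)=N^2-1$ factors $1+x$, where the numbers $x$ are nonnegative and add up
to at most $3NHq_e$. The inequality of arithmetic and geometric means finishes the
proof.
\end{proof}

\section{Return to the proof of Theorem \ref{main}}
We now use the cycles of $G$ to construct elements of $\mh_1$.

\subsection{Perturbations of $F$}
Let $t>0$. A circulation modulo $2$ on $G(t)$ is a union of arc-disjoint cycles.
Sending one unit around each cycle lifts it to a circulation with values $0,\pm1$.
Choose one such lift for each circulation modulo $2$, and let $\Psi_t$ be the
resulting set of integer functions on $\Delta$ vanishing on the boundary. Reduction
modulo $2$ maps $\Psi_t$ bijectively onto a $\ZZ/2$-vector space of functions, of
dimension $d(t)$. By \eqref{norms},
\begin{equation}\label{psibound}
|\partial_e\psi|\leq2,\qquad|m_e(\psi)|\leq3\qquad(\psi\in\Psi_t).
\end{equation}
Call an interior edge $e$ \emph{$t$-tight} if $3m_e<t$.

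\begin{lemma}\label{tight}
Let $\psi\in\Psi_t$.
\begin{enumerate}
\item[(i)] If, in local notation, $e_1$ and $e_2$ are $t$-tight, then $\psi$ has
slope zero on $y_1y_2$ and on $e_3$.
\item[(ii)] If $e$ is $t$-tight, then $m_e(\psi)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first bound some of the numbers $p_e$. Let $h\in\pi^{-1}(F)$. Subtracting an
integral affine function changes no $\|\alpha_e(h)\|$ and no slack. So we may assume
$h\leq h(Ny)=0$, and use the local notation with $z=0$. The increments of $h$ along
$Ne_i$, moving away from $Ny$, are nonpositive and add up to $-Ns_i$. Hence
$\|\alpha_{e_i}(h)\|\leq s_i$.

Suppose $e_1,e_2$ are interior, and apply Lemma \ref{rhombus} to $NR_{e_1}$ and
$NR_{e_2}$. The $l$-th increment from $Ny_2$ to $Ny_1$ is at least the $l$-th
increment from $Ny$ to $Ny_0$, and at most the $l$-th increment from $Ny_3$ to $Ny$.
Hence $\|\alpha_{y_1y_2}(h)\|\leq s_0+s_3$. By \eqref{local},
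$$s_0+s_3=m_{e_1}+m_{e_2},\qquad s_0+s_2+s_4=m_{e_1}+m_{e_2}+m_{e_3},$$
the second identity holding when $e_3$ is also interior. We conclude:
\begin{enumerate}
\item[(A)] If $e_1,e_2$ are $t$-tight, then $p_{y_1y_2}<t$ and $p_{e_3}<t$.
\item[(B)] If $e_1,e_2,e_3$ are $t$-tight, then $p_{e_2}<t$.
\end{enumerate}

We prove (i). By construction, $\partial_a\psi=0$ for every edge $a\notin X$ with
$p_a<t$. So (A) settles each of the two edges in question, unless it lies in $X$.

Suppose $y_1y_2\in X$. This edge precedes $e_1$, so it is $t$-tight. Applying (A) at
the other two corners of the triangle $yy_1y_2$ gives $p_{e_1},p_{e_2}<t$. Neither
$e_1$ nor $e_2$ lies in $X$, so $\psi$ is constant on this triangle.

Suppose $e_3\in X$. This edge precedes $e_2$, so it is $t$-tight. Then $p_{e_2}<t$
by (B), and $p_{y_2y_3}<t$ by (A). Neither $e_2$ nor $y_2y_3$ lies in $X$, so $\psi$
is constant on the triangle $yy_2y_3$.

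We prove (ii). If $e\in X$, then $q_e=m_e<t$, so $m_e(\psi)=u_e(\psi)=0$. Otherwise
some side of $R_e$ is an interior edge preceding $e$, and is therefore $t$-tight.
Call it $e_1$, with $e=e_2$. The two edges in (i) are then opposite sides of $R_e$.
\end{proof}

Define
$$\mg=\{g\in\mh_1: |\partial_eg-\partial_eF|<3\text{ for all edges }e\},$$
$$\Psi=\Bigl\{6\sum_{j\geq0}2^j\psi_j:\ \psi_j\in\Psi_{240\cdot2^j}\Bigr\}.$$
The set $\mg$ is nonempty by Proposition \ref{decomp}. The sums defining $\Psi$ are
finite, because $\Psi_t=\{0\}$ for large $t$. The set $\Psi$ accounts for the arcs
of large capacity.

\begin{proposition}\label{large}
We have
$$|\Psi|\geq\prod_{e\in B}\max\Bigl(1,\frac{q_e}{240}\Bigr),\qquad
c(1)\geq|\mg|\,|\Psi|,\qquad \rho(F)\geq|\Psi|^{N-1}.$$
\end{proposition}
\begin{proof}
The sum $\sum2^j\psi_j$ determines $\psi_0$ by reduction modulo $2$, then $\psi_1$,
and so on. Thus $|\Psi|=\prod_j2^{d(240\cdot2^j)}$. An arc $e\in B$ with
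$q_e\geq240$ is counted here for $1+\lfloor\log_2(q_e/240)\rfloor$ values of $j$.
This gives the first inequality.

We claim that $g+\psi-\psi'\in\mh_1$ whenever $g\in\mg$ and $\psi,\psi'\in\Psi$. By
Lemma \ref{tight}, $m_e(\psi_j)=0$ unless $2^j\leq m_e/80$. So if $m_e<80$, the
slack of $g$ at $e$ is unchanged. If $m_e\geq80$, then \eqref{psibound} gives
$$|m_e(\psi)|\leq6\cdot3\cdot\frac{2m_e}{80}=0.45\,m_e,$$
and likewise for $\psi'$. Since $m_e(g)>m_e-6$, the new slack exceeds
$0.1\,m_e-6>0$. This proves the claim.

The slopes of two elements of $\mg$ differ by less than $6$, so distinct elements
are distinct modulo $6$. The hives $g+\psi$ are therefore all different, which gives
the second inequality.

Finally, Proposition \ref{decomp} gives $NF=g_1+\dots+g_N$ with $g_i\in\mg$. Choose
any $\phi_1,\dots,\phi_{N-1}\in\Psi$, and put $\phi_0=\phi_N=0$. The hives
$g_i+\phi_i-\phi_{i-1}$ also add up to $NF$, and different choices give different
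$N$-tuples.
\end{proof}

\subsection{The conclusion of the proof}
The arcs of small capacity are accounted for by $\mg$, through the following
estimate. It is proved in Section \ref{smallproof}.

\begin{proposition}\label{small}
For every integer $k\geq1$, we have $d(1/k)\leq432\,k\log_2|\mg|$.
\end{proposition}

The function $d(t)$ is weakly decreasing, and constant on $(0,1/N]$. Therefore
\begin{align*}
\sum_{e\in B}\min(q_e,240)=\int_0^{240}d(t)\,dt
&\leq\frac{d(1/N)}{N}+\sum_{k=1}^{N-1}\frac{d(1/(k+1))}{k(k+1)}+239\,d(1)\\
&\leq432\,(H+240)\log_2|\mg|.
\end{align*}
For any $q\geq0$ we have $1+\delta q\leq\max(1,q/240)\,(1+\delta\min(q,240))$. So
Propositions \ref{upper} and \ref{large} give
\begin{equation}\label{combine}
|\pi^{-1}(F)|\leq|\Psi|^{N^2-1}\exp\Bigl(3NH\sum_{e\in B}\min(q_e,240)\Bigr).
\end{equation}
Since $3\cdot432/\ln2<1870$, the exponential is at most $|\mg|^\theta$. Using
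Proposition \ref{large} again,
$$|\pi^{-1}(F)|\leq\rho(F)\,|\Psi|^{N^2-N}|\mg|^{\theta}
\leq\rho(F)\,c(1)^{\max(N^2-N,\,\theta)}.$$
This is \eqref{goal}, and Theorem \ref{main}(b) follows.

For (a) we need $N+\theta\leq N^2$. As $H\leq1+\ln N$, it suffices that
$$\frac{1+1870\,(1+\ln N)(241+\ln N)}{N}\leq1.$$
The left side is less than $0.83$ at $N=10^7$, and decreases from there on. Part (c)
is proved in the appendix.

\begin{remark}
The number $|B|$ is the dimension of the space of circulations, namely
$\binom{n-1}{2}$. So \eqref{combine} also gives
$c(N)\leq e^{720NH\binom{n-1}{2}}c(1)^{N^2}$ for every $N\geq2$. Thus for partitions
with a bounded number of columns, and any number of rows, the exponent $N^2$ is valid
for each $N$ up to a constant factor.
\end{remark}

\subsection{Arcs of small capacity}\label{smallproof}
Adding an element of $\Psi_{1/k}$ to an integer hive need not give a hive. We add a
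small multiple of it instead, and return to integer hives by Lemma \ref{closure} and
Proposition \ref{decomp}.

\begin{proof}[Proof of Proposition \ref{small}]
Put $t=1/k$, $M=9k$ and $\eta=1/(3M)$. Apply Proposition \ref{decomp} to the hive
$MF$, take one of the resulting integer hives, and divide it by $M$. Call the result
$F_1$. If $z$ supports $F$ at $y$, then $Mz$ supports $MF$ there, and hence $z$
supports $F_1$ there. So $F_1$ is a supported hive with values in $\frac1M\ZZ$ and
the boundary values of $F$. Moreover
$$|\partial_eF_1-\partial_eF|<2/M,\qquad|m_e(F_1)-m_e|<3/M=t/3.$$
In particular, if $e$ is not $t$-tight then $m_e(F_1)$ is positive, and so is at
least $1/M$. Let $\psi\in\Psi_t$. By Lemma \ref{tight}(ii) and \eqref{psibound}, both
functions
$$E_\pm=F_1\pm\eta\psi$$
are hives. Their values lie in $\eta\ZZ$.

For $z\in\Lambda^*$, let $P_z\subseteq\Delta$ be the set where $F_1-z$ is maximal,
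and let $A_z=P_z\cap\Lambda$. The set $P_z$ is a point, a segment or a polygon, and
is an intersection of half-planes bounded by lattice lines. Since $F_1$ is supported,
the sets $A_z$ cover the vertices of $\Delta$.

\smallskip
\noindent\emph{Step 1. The function $\psi$ is affine on $P_z$, and any two of its
values on $A_z$ differ by at most $4$.}

The concave functions $E_+$ and $E_-$ have an affine sum on $P_z$, so both are affine
there. This gives the first statement.

Let $x,x'\in A_z$. Write $x'-x=iw+jw'$, where $i,j\geq0$ and $w,w'$ are unit vectors
of $\Lambda$ at an angle of $60^\circ$. Any half-plane which is bounded by a lattice
line and contains $x,x'$ contains the parallelogram $x+[0,i]w+[0,j]w'$. So $P_z$
contains it too.

Suppose $i\geq2$. Then $F_1$ is affine along the two edges parallel to $w$ at
$y=x+w$. Call them $e_0,e_3$, choosing the local notation so that $e_1,e_2$ are
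interior edges. By \eqref{local}, $m_{e_1}(F_1)+m_{e_2}(F_1)=0$. So $e_1,e_2$ are
$t$-tight, and by Lemma \ref{tight}(i) the function $\psi$ is constant on $P_z$ in
the direction $w$. If instead $i\leq1$, we use \eqref{psibound}. In either case the
displacement $iw$ changes $\psi$ by at most $2$. The same holds for $jw'$.

\smallskip
\noindent\emph{Step 2. For every $z\in\Lambda^*$,}
\begin{equation}\label{transform}
E_\pm^*(z)=F_1^*(z)+\eta\max_{A_z}(\pm\psi).
\end{equation}

Let $x$ maximize $\pm\psi$ on $A_z$. Moving from $x$ to a neighbor in $A_z$ does not
increase $E_\pm-z$. Moving to a neighbor outside $A_z$ lowers $F_1-z$ by at least
$1/M$, and changes $\eta\psi$ by at most $2\eta<1/M$. So $x$ is a local maximum of
the hive $E_\pm-z$, and hence a global one.

\smallskip
\noindent\emph{Step 3. As $\psi$ runs over $\Psi_t$, the pair
$(\overline E_+,\overline E_-)$ takes at most $|\mg|^{54k}$ values.}

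Given a vertex $y$, choose $z$ with $y\in A_z$. Steps 1 and 2 give
$$E_\pm(y)\leq\overline E_\pm(y)\leq E_\pm^*(z)+z(y)\leq E_\pm(y)+4\eta.$$
The slopes of $\overline E_\pm$ thus differ from those of $F$ by less than
$4\eta+2\eta+2/M=4/M<1$. By Lemma \ref{closure} and Proposition \ref{decomp}, each of
$3M\overline E_+$ and $3M\overline E_-$ is a sum of $3M=27k$ elements of $\mg$.

\smallskip
\noindent\emph{Step 4. The pair $(\overline E_+,\overline E_-)$ determines, for each
$z$, whether all values of $\psi$ on $A_z$ are even.}

Since $(\overline E_\pm)^*=E_\pm^*$, equation \eqref{transform} recovers the maximum
and minimum of $\psi$ on $A_z$. If $P_z$ is a point or a segment, these determine the
set of values of the affine function $\psi$ on $A_z$. Otherwise $P_z$ contains a unit
triangle. Two sides of this triangle are not in $X$, and on them $\psi$ has slope $0$
or $\pm1$. So the values on $A_z$ are all even exactly when the maximum and the
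minimum are the same even number.

\smallskip
\noindent\emph{Step 5. The pair $(\overline E_+,\overline E_-)$ takes at least
$2^{d(t)/8}$ values.}

Choose $\psi\in\Psi_t$ uniformly at random. Its reduction modulo $2$ is uniform on a
vector space of dimension $d(t)$. Let $A_{z_1},\dots,A_{z_l}$ cover the vertices of
$\Delta$. Let $\xi_i$ be the restriction of $\psi$ modulo $2$ to $A_{z_i}$, and let
$I_i$ be the indicator of the event $\xi_i=0$.

By Step 1, $\xi_i$ is determined by its values on a single vertex, edge or unit
triangle of $P_{z_i}$. So it is uniform on a vector space of dimension at most $3$,
and $\Pr(\xi_i=0)\geq1/8$. Given $\xi_1,\dots,\xi_{i-1}$, it is uniform on a coset of
a fixed subspace, of dimension $d_i$ say. The $\xi_i$ together determine $\psi$
modulo $2$, so $\sum d_i=d(t)$.

Write $\Ent$ for Shannon entropy in bits. Whenever $\xi_i=0$ occurs, its conditional
probability given $\xi_1,\dots,\xi_{i-1}$ is $2^{-d_i}$. Keeping only these terms in
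the conditional entropy, we get
$$\Ent(I_i\mid I_1,\dots,I_{i-1})\geq\Ent(I_i\mid\xi_1,\dots,\xi_{i-1})
\geq d_i\Pr(\xi_i=0)\geq d_i/8.$$
By the chain rule, $(I_1,\dots,I_l)$ has entropy at least $d(t)/8$, so it takes at
least $2^{d(t)/8}$ values. By Step 4 it is a function of
$(\overline E_+,\overline E_-)$.

\smallskip
Steps 3 and 5 give $d(t)/8\leq54k\log_2|\mg|$, as required.
\end{proof}

\appendix
\section{Optimality of the exponent}
We prove Theorem \ref{main}(c). Let $n\geq3$, and let $\ell_k\in\Lambda^*$ be a
primitive form vanishing on $v_k$. For a function $\varphi$ of one variable, the
slacks of $\varphi\circ\ell_k$ vanish except on edges parallel to $v_k$, where they
are the negatives of second differences of $\varphi$. So the integer hive $F_0$ on
$\Delta$ with values $-\sum_k\ell_k^2$ at the vertices has all slacks equal to $2$.
Let $Q_N$ be the polytope of real hives on $N\Delta$ which agree with
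$x\mapsto NF_0(x/N)$ on the boundary, and define $Q_1$ likewise. Then
$\dim Q_1=\binom{n-1}{2}$. We claim that for fixed $N$,
\begin{equation}\label{dimension}
\dim Q_N\geq N^2n^2/2-O(n).
\end{equation}

Put $b_e=0$ if $e$ is a boundary edge of $\Delta$ or a side of one of the three
corner triangles, and $b_e=1$ otherwise. On a unit triangle, let $b_k$ be the number
on the side parallel to $v_k$. Up to order, $(b_1,b_2,b_3)$ is $(0,0,0)$, $(0,1,1)$
or $(1,1,1)$. Define a quadratic function on that triangle by
$$D=\sum_{k=1}^3a_k\{\ell_k\}(1-\{\ell_k\}),\qquad
a_k=\frac{b_1+b_2+b_3}{2}-b_k\geq0,$$
where braces denote fractional parts. Along an edge $e$, parametrized by
$s\in[0,1]$, we have $D=b_es(1-s)$. So these functions glue to a continuous function
on $\Delta$ which vanishes on the boundary.

For small $\varepsilon>0$, put $h(x)=N(F_0+\varepsilon D)(x/N)$ at the vertices of
$N\Delta$. If the short diagonal of a unit rhombus of $N\Delta$ lies on some $Ne$,
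its slack is positive because of $F_0$. Any other unit rhombus lies in the dilate of
a single unit triangle of $\Delta$, and its slack is a positive multiple of one of
the $a_k$. Thus $h\in Q_N$. At a vertex whose distance from the boundary exceeds
$3N$, every slack involving that vertex is positive. The values of $h$ at all such
vertices can be perturbed independently, which proves \eqref{dimension}.

After adding a linear form, the boundary slopes of $qF_0$ come from a triple of
partitions as in Section \ref{setting}, for each positive integer $q$. For this
triple, $c(1)$ and $c(N)$ count the lattice points of $qQ_1$ and $qQ_N$. Let $q$ tend
to infinity through multiples of a common denominator of the vertices of these
polytopes. Then $c(1)\to\infty$, and
$$\frac{\log c(N)}{\log c(1)}\longrightarrow\frac{\dim Q_N}{\dim Q_1}
\geq N^2-O(1/n).$$
The right side exceeds $\gamma$ when $n$ is large. \qed

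\begin{thebibliography}{99}
\bibitem{Baez} J. Baez, \emph{Spin networks in gauge theory}, Adv. Math. 117 (1996),
253--272.
\bibitem{BT} S. Baum and L. E. Trotter, \emph{Integer rounding and polyhedral
decomposition for totally unimodular systems}, in: Optimization and Operations
Research (Bonn, 1977), Springer, 1978, 15--23.
\bibitem{Bel} P. Belkale, \emph{Geometric proof of a conjecture of Fulton}, Adv.
Math. 216 (2007), 346--357.
\bibitem{Buch} A. Buch, \emph{The saturation conjecture (after A. Knutson and
T. Tao)}, Enseign. Math. 46 (2000), 43--60.
\bibitem{BI} P. B\"urgisser and C. Ikenmeyer, \emph{Deciding positivity of
Littlewood-Richardson coefficients}, SIAM J. Discrete Math. 27 (2013), 1639--1681.
\bibitem{CDW} C. Chindris, H. Derksen and J. Weyman, \emph{Counterexamples to
Okounkov's log-concavity conjecture}, Compos. Math. 143 (2007), 1545--1557.
\bibitem{DW} H. Derksen and J. Weyman, \emph{The combinatorics of quiver
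representations}, Ann. Inst. Fourier 61 (2011), 1061--1131.
\bibitem{GPS} A. Garber, I. Pak and Z. Slonim, \emph{On stretched Kostka
polynomials}, arXiv:2611.18973.
\bibitem{Ike} C. Ikenmeyer, \emph{Small Littlewood-Richardson coefficients},
J. Algebraic Combin. 44 (2016), 1--29.
\bibitem{Kar} A. Karzanov, \emph{Integer concave cocirculations and honeycombs},
arXiv:math/0401313.
\bibitem{KTT} R. C. King, C. Tollu and F. Toumazet, \emph{Stretched
Littlewood-Richardson and Kostka coefficients}, CRM Proc. Lecture Notes 34 (2004),
99--112.
\bibitem{KT} A. Knutson and T. Tao, \emph{The honeycomb model of
$\GL_n(\mathbb C)$ tensor products I}, J. Amer. Math. Soc. 12 (1999), 1055--1090.
\bibitem{KTW} A. Knutson, T. Tao and C. Woodward, \emph{The honeycomb model of
$\GL_n(\mathbb C)$ tensor products II}, J. Amer. Math. Soc. 17 (2004), 19--48.
\bibitem{Mur} K. Murota, \emph{Discrete Convex Analysis}, SIAM, 2003.
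\bibitem{Ok} A. Okounkov, \emph{Why would multiplicities be log-concave?},
arXiv:math/0002085.
\bibitem{Res} N. Ressayre, \emph{A short geometric proof of a conjecture of Fulton},
arXiv:0901.3633.
\bibitem{She} C. Sherman, \emph{Geometric proof of a conjecture of King, Tollu, and
Toumazet}, arXiv:1505.06551.
\bibitem{Top} D. Topkis, \emph{Minimizing a submodular function on a lattice}, Oper.
Res. 26 (1978), 305--321.
\bibitem{Zel} A. Zelevinsky, \emph{A generalization of the Littlewood-Richardson rule
and the Robinson-Schensted-Knuth correspondence}, J. Algebra 69 (1981), 82--94.
\end{thebibliography}
\end{document}
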